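# The shape and position of kinetic KPP fronts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large-time shape of solutions of the kinetic Fisher–KPP equation in every dimension. For bounded velocities with a spectral gap, and for the Fokker–Planck operator, compactly supported data converge in each direction to a planar wave of minimal speed. This holds even when the velocity eigenvalue problem has no regular solution. In the regular case we prove the Bramson–Gärtner logarithmic delay with $o(1)$ precision. For scattering operators with velocities unbounded in every direction, all solutions flatten in space and become logistic in time, whatever the velocity tail. For the Gaussian BGK equation we compute the arrival time of the accelerating front up to $o(1)$.

## 1. Introduction and results

We study the equation considered by Bouin [1]:
$$\partial_tf+v\cdot\nabla_xf=Lf+r\rho\,(M-f),\qquad \rho=\int f\,dv,\qquad x\in\mathbb R^n,\quad r>0. \tag{1}$$
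Here $L$ is a mass-preserving collision operator whose equilibrium is the probability density $M(v)$.

### Previous results

Bouin [1] derived a Hamilton–Jacobi limit for bounded velocities, assuming that a velocity eigenvalue problem is solvable. He left the Fokker–Planck operator open. More is known for the BGK operator $Lf=M\rho-f$.

* For bounded velocities in dimension one, Cuesta–Hittmeir–Schmeiser [5] and Bouin–Calvez–Nadin [2] constructed travelling waves and proved weighted $L^2$ stability. The spreading speed is found in [2].
* Bouin–Caillerie [3] obtained waves and spreading speeds in all dimensions, including singular cases where the eigenvalue problem degenerates.
* For Gaussian velocities in dimension one the front moves like $t^{3/2}$ [2]. Bouin–Calvez–Grenier–Nadin [4] found the leading constant.

These results locate the front to leading order. To my knowledge, neither convergence to a profile from localized data nor a second term in the position was known for (1).

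For the parabolic KPP equation both are classical [6, 7, 8]; see [9] for lattices. For two other structured models in dimension one, the logarithmic delay is known up to $O(1)$ [10, 11]. Related work on acceleration includes [12], where logistic profiles serve as barriers, and [13] on branching random walks.

### Setting

Put $u=f/M$ and $\mathcal Au=L(Mu)/M$. We assume that $\mathcal A$ generates a right-continuous Markov process $V_t$ with invariant law $M$. Let $Y_t=\int_0^tV_s\,ds$. We write $\mathbb E_v$ when $V_0=v$, and $\mathbb E$ when $V_0$ has law $M$. The solution of (1) is the unique mild solution, defined by
$$1-u(t,x,v)=\mathbb E_v\Big[\big(1-u_0(x-Y_t,V_t)\big)\,e^{-r\int_0^t\rho(t-s,\,x-Y_s)\,ds}\Big],\qquad \rho=\int u\,dM. \tag{2}$$
Unless stated otherwise, $0\le u_0\le1$, $u_0$ is not a.e. zero, and $u_0$ has compact support in $x$.

A *scattering operator* is $\mathcal Ag(v)=\int k(v,v')(g(v')-g(v))\,dM(v')$ with $0<\delta\le k\le C$. BGK is the case $k\equiv1$. We consider two classes.

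**Class I.** Either $\mathcal A=\Delta_v-v\cdot\nabla_v$ (Fokker–Planck), or all of the following hold:

* $M$ has bounded support and mean zero;
* $-\langle\mathcal Ag,g\rangle_{L^2(M)}\ge\delta\operatorname{Var}_Mg$ for some $\delta>0$;
* $Y_t$ has a density for $t>0$.

**Class II.** $\mathcal A$ is a scattering operator and $\operatorname{supp}M$ lies in no half-space.

For scattering operators $Y_t$ has a density, as one sees by conditioning on the jump times. So a scattering operator with radial $M$ belongs to exactly one of the two classes. Class I also contains the smooth Neumann diffusions of [1] on a centred bounded domain, where the density comes from Hörmander's theorem.

Define
$$H(\lambda)=\inf\Big\{\mu:\ r\!\int_0^\infty\! e^{-\mu\tau}\,\mathbb Ee^{\lambda\cdot Y_\tau}d\tau\le1\Big\},\qquad \mathcal W=\{w:\ \lambda\cdot w\le H(\lambda)\ \text{for all }\lambda\}.$$
This Hamiltonian needs no eigenfunction, and it is convex by Hölder's inequality. We write $z=(t,x)$ and $Z_\tau=(\tau,Y_\tau)$.

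**Theorem 1 (convergence to the minimal wave).** *In Class I, $\mathcal W$ is a convex body containing $0$ in its interior. As $t\to\infty$, $\rho(t,tw)\to1$ for $w\in\operatorname{int}\mathcal W$ and $\rho(t,tw)\to0$ for $w\notin\mathcal W$.*

*Fix $w\in\partial\mathcal W$. There is a unique $\lambda$ with $\lambda\cdot w=H(\lambda)$. Put $\theta(t,x)=H(\lambda)t-\lambda\cdot x$. There is a unique nondecreasing $\Phi$ with $\Phi(-\infty)=0$, $\Phi(0)=\frac12$ and*
$$\Phi(s)=\int U(s,v)\,dM(v),\qquad U(s,v)=\mathbb E_v\Big[1-e^{-r\int_0^\infty\Phi(s-\theta(Z_\tau))\,d\tau}\Big]. \tag{3}$$
*It is an increasing homeomorphism from $\mathbb R$ onto $(0,1)$. If $t_k\to\infty$, $x_k/t_k\to w$ and $\rho(z_k)\to\Phi(s_0)$, then*
$$u(z_k+z,\cdot)\to U(s_0+\theta(z),\cdot)\quad\text{in }L^1(M),\text{ locally uniformly in }z.$$
*Moreover, there is $m(t)=o(t)$ such that*
$$\sup_{\sigma\ge0}\big|\rho(t,\sigma w)-\Phi\big(\theta(t,\sigma w)-m(t)\big)\big|\to0. \tag{4}$$

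The limit is a planar wave in the direction $e=\lambda/|\lambda|$. Its speed is $H(\lambda)/|\lambda|=\min_{s>0}H(se)/s$.

Call $w$ *regular* if $H(\lambda)>H_0(\lambda):=\limsup_{t\to\infty} t^{-1}\log\mathbb Ee^{\lambda\cdot Y_t}$. This holds whenever $\mathbb Ee^{\lambda\cdot Y_t}\ge ce^{H_0(\lambda)t}$. Hence every $w$ is regular for Fokker–Planck and for Neumann diffusions. For BGK, regularity means that $\lambda/(1+r)$ lies outside the singular set of [3].

**Theorem 2 (logarithmic delay).** *If $w$ is regular, there is a constant $m_\infty(w,u_0)$ such that*
$$m(t)=\frac{n+2}{2}\log t+m_\infty+o(1).$$

**Theorem 3 (universal profile of accelerating fronts).** *In Class II, let $0\le u_0\le1$ be arbitrary. If $t_k\to\infty$ and $\rho(z_k)\to\varrho\in[0,1]$, then*
$$u(t_k+t,x_k+x,\cdot)\to\frac{\varrho e^{rt}}{1-\varrho+\varrho e^{rt}}\quad\text{in }L^1(M),\text{ locally uniformly in }(t,x).$$
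*For nonzero compactly supported data there is a function $T(x)$ such that*
$$\sup_{t\ge0}\Big|\rho(t,x)-\frac1{1+e^{-r(t-T(x))}}\Big|\to0\qquad\text{as }|x|\to\infty.$$

**Theorem 4 (Gaussian BGK).** *Let $k\equiv1$, let $M$ be the standard Gaussian, and let $u_0=\rho_0(x)$. Put $a=1+r$ and*
$$\mathfrak C=\int\rho_0\,dx+a\int_0^\infty\!\!\int e^{-rt}\rho\,dx\,dt .$$
*Then $\mathfrak C<\infty$ and*
$$rT(x)=\frac32(a|x|)^{2/3}+\frac{2n-1}3\log|x|-\log\frac{a^{(n+1)/3}\,e^{(3+r)/(2r)}\,\mathfrak C}{\sqrt3\,(2\pi)^{(n-1)/2}}+o(1).$$

Thus the Gaussian front is a logistic curve of width of order $\sqrt t$, centred at radius
$$\frac1a\Big(\frac{2rt}3\Big)^{3/2}-\frac1a\Big(\frac{2rt}3\Big)^{1/2}\Big(\big(n-\tfrac12\big)\log t+\mathrm{const}+o(1)\Big).$$
We do not determine $m(t)$ in non-regular directions, nor $T(x)$ for other tails.

### Method and credits

The two main new tools are a nonlinear Harnack inequality (Proposition 8) and a nonlinear Liouville theorem (Proposition 9). They adapt the entropy method for random walks [14] and the martingale proof of the Choquet–Deny theorem. The spreading argument follows the tradition of Diekmann, Thieme and Weinberger.

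Section 5 uses the comparison with a Dirichlet problem from [6, 15] and an analogue of the Lalley–Sellke derivative martingale. Section 7 uses the one-big-jump principle, whose relevance to (1) is credited in [4] to Jara and Mallein.

Constants $c,C>0$ may change from line to line and may depend on $w$ and $u_0$.

## 2. A scalar equation, and spreading

Set $\rho=0$ for $t<0$. Write $\xi=(\tau,y)$ and
$$\kappa(d\xi)=r\,d\tau\,\mathbb P(Y_\tau\in dy),\qquad \pi=e^{-r\tau}\kappa .$$
Both measures are absolutely continuous, and $\pi$ is a probability. We often use that the convolution of two nonzero absolutely continuous measures has a density bounded below on some ball.

For bounded $g\ge0$ put
$$K_g\phi(z)=\mathbb E\int_0^\infty r\,\phi(z-Z_\tau)\,e^{-r\int_0^\tau g(z-Z_s)ds}\,d\tau,\qquad \mathcal Ng=K_gg=\mathbb E\big[1-e^{-r\int_0^\infty g(z-Z_s)ds}\big].$$
The map $\mathcal N$ is increasing and commutes with translations, while $K_g$ decreases with $g$. Integrating (2) in $v$ gives
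$$\rho=\mathcal N\rho+b,\qquad b(z)=\mathbf 1_{t\ge0}\,\mathbb E\big[u_0(x-Y_t,V_t)e^{-r\int_0^t\rho(z-Z_s)ds}\big]. \tag{5}$$
Let $K=K_\rho$. Conditioning on $Y_\tau$ gives
$$K\phi(z)=\int\omega(z,\xi)\,\phi(z-\xi)\,\kappa(d\xi),\qquad e^{-r\tau}\le\omega\le1 .$$
Since $\kappa^{*j}\{\tau\le t\}=(rt)^j/j!$, we have $\rho=\sum_{j\ge0}K^jb$.

**Lemma 5.** *For bounded $g\ge0$ and $0\le a_-\le1\le a_+$,*
$$(a_-\mathcal N\rho-\mathcal Ng)_+\le K(a_-\rho-g)_+,\qquad(\mathcal Ng-a_+\mathcal N\rho)_+\le K(g-a_+\rho)_+ .$$

*Proof.* We have $\mathcal Ng\ge\mathcal N(g\wedge a_-\rho)\ge K(g\wedge a_-\rho)$ and $\mathcal Ng\le\mathcal N(g\vee a_+\rho)\le K(g\vee a_+\rho)$. ∎

Let $G_w(\lambda)=\int e^{\lambda\cdot(y-w\tau)}d\kappa$, and let $\mathcal C$ be the interior of the convex hull of $\operatorname{supp}M$. Since $Y_\tau/\tau\to V_0$ as $\tau\to0$,
$$\kappa\{e\cdot(y-w\tau)>0\}>0\qquad\text{for }w\in\mathcal C,\ |e|=1. \tag{6}$$
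By compactness, $G_w(\lambda)\ge c|\lambda|$ locally uniformly in $w\in\mathcal C$. This coercivity persists when $\kappa$ is restricted to a large ball.

In Class II, the first jump of $V$ occurs after time $\tau$ with probability at least $e^{-C\tau}$, whatever $V_0$ is. Hence $H(\lambda)=\infty$ for $\lambda\ne0$, and $\mathcal W=\mathcal C=\mathbb R^n$.

**Lemma 6.** *In Class I:*

1. *$1\le\mathbb Ee^{\lambda\cdot Y_t}\le e^{C_0|\lambda|^2t}$, and $t\mapsto\log\mathbb Ee^{\lambda\cdot Y_t}$ is Lipschitz.*
2. *$\mathcal W$ is a compact subset of $\mathcal C$.*
3. *For $w\in\partial\mathcal W$ we have $G_w\ge1$, with equality at exactly one $\lambda$. This is the unique solution of $\lambda\cdot w=H(\lambda)$, and $G_w(\beta\lambda)<\infty$ for $0<\beta\le1$.*
4. *For every $\lambda$, $\rho(t,x)\le C_\lambda(1+t)e^{H(\lambda)t-\lambda\cdot x}$.*

*Proof.* (1) For Fokker–Planck the logarithm equals $|\lambda|^2(t-1+e^{-t})$. For bounded velocities only the upper bound needs proof. If $\|g\|_{L^2(M)}=1$, then $|\int\lambda\cdot v\,g^2dM|\le C|\lambda|(\operatorname{Var}g)^{1/2}$. So the quadratic form of $\mathcal A+\lambda\cdot v$ is at most $C_0|\lambda|^2$.

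(2) By (1), $r\le H\le r+C_0|\lambda|^2$, so $\mathcal W$ is compact. For bounded velocities, fix a unit vector $e$ and let $\bar v=\max_{\operatorname{supp}M}e\cdot v$. For large $s$,
$$\int\big(\delta/2+s(\bar v-e\cdot v)\big)^{-1}dM\le(r+\delta)^{-1}.$$
Let $\Pi g=\int g\,dM$. By Cauchy–Schwarz and the spectral gap, the form of $\mathcal B=\mathcal A+se\cdot v+r\Pi$ is at most $s\bar v-\delta/2$. The function $\nu(t)=\langle e^{t\mathcal B}1,1\rangle$ solves $\nu=\nu_0+r\nu_0*\nu$, where $\nu_0(t)=\mathbb Ee^{se\cdot Y_t}$. Taking Laplace transforms gives $H(se)\le s\bar v-\delta/2$. Thus $e\cdot w<\bar v$ on $\mathcal W$.

(3) Take $w_j\to w$ outside $\mathcal W$, and $\lambda_j$ with $G_{w_j}(\lambda_j)\le1$. Coercivity and Fatou's lemma give $\lambda$ with $G_w(\lambda)\le1$. As $w\in\mathcal W$, this inequality is equivalent to $\lambda\cdot w=H(\lambda)$.

For any such $\lambda$, the point $\beta(\lambda\cdot w,\lambda)$ is interior to the domain of the Laplace transform of $\kappa$. This holds for small $\beta>0$ by (1), and then for all $\beta\in(0,1)$ by convexity. So $G_w(\beta\lambda)<1$ would imply $H(\beta\lambda)<\beta\lambda\cdot w$, which is false. Letting $\beta\uparrow1$ gives $G_w(\lambda)=1$. Uniqueness follows from strict convexity.

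(4) The function $\hat k(t)=re^{-H(\lambda)t}\mathbb Ee^{\lambda\cdot Y_t}$ has integral at most $1$, so it is bounded by (1). Also $b\le Ce^{-\lambda\cdot x}\mathbb Ee^{\lambda\cdot Y_t}$. Therefore
$$\rho\,e^{\lambda\cdot x-H(\lambda)t}\le C\sum_{j\ge1}\hat k^{*j}(t)\le C(1+t),$$
because renewal functions grow at most linearly. ∎

Since $H\ge r$, part 3 shows that $0\in\operatorname{int}\mathcal W$. Part 4 gives $\rho(t,tw)\to0$ uniformly on closed sets disjoint from $\mathcal W$.

**Lemma 7.** *In both classes, $\rho(t,tw)\to1$ locally uniformly in $w\in\operatorname{int}\mathcal W$.*

*Proof.* We have $\rho\ge\pi*\rho$, which is continuous and not zero. So $\rho$ is bounded below on some ball $z_1+B$, with $B$ centred at $0$.

Let $\kappa_R=(1-1/R)\kappa|_{\{|\xi|\le R\}}$. If $0\le g\le\rho$ and $\|g\|_\infty$ is small, then $\rho\ge\mathcal Ng\ge\kappa_R*g$. By iteration, $\rho\ge\kappa_R^{*N}*g$ when $\|g\|_\infty$ is small in terms of $R$ and $N$.

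For $w\in\operatorname{int}\mathcal W$ we have $G_w>1$ everywhere. By coercivity and monotone convergence, the function $G_w$ computed with $\kappa_R$ has a minimum larger than $1$ when $R$ is large. Tilting $\kappa_R$ at the minimizer gives a probability with mean $\bar\tau(1,w)$, for some $\bar\tau>0$. By Chebyshev's inequality, $\kappa_R^{*N}$ gives mass at least $e^{cN}$ to some unit ball within $O(\sqrt N)$ of $N\bar\tau(1,w)$.

A fixed power $\kappa_R^{*N_0}$ has a density bounded below on a ball of any prescribed radius. So for large $N$, $\kappa_R^{*(N+N_0)}$ has density at least $1/|B|$ on $\zeta+3B$, where $\zeta=N\bar\tau(1,w)+O(\sqrt N)$. For small $\eta$ and all $z$, it follows that
$$\rho\ge\eta\text{ on }z+B\quad\Longrightarrow\quad\rho\ge\eta\text{ on }z+\zeta+2B .$$

Apply this at the vertices of a polytope in $\operatorname{int}\mathcal W$ whose interior contains a given compact set $S$. We get $\rho\ge\eta$ on $z_1+\sum n_i\zeta_i+(1+\sum n_i)B$ for all integers $n_i\ge0$. These sets cover $\{x\in tS\}$ for large $t$. Finally, on a slightly smaller cone, (5) gives $1-\rho\le e^{-r\eta T}+o(1)$ for every $T$. ∎

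## 3. A nonlinear Harnack inequality

In Sections 3–5 we work in Class I and fix $w$, $\lambda$, $\theta$ as in Theorem 1. Put $h=e^{-\theta}\rho$ and $\hat\kappa=e^{-\theta}\kappa$. By Lemma 6, $\hat\kappa$ is a probability and $h\le C(1+t)$.

**Proposition 8.** *There are $C,\varepsilon_0>0$ with the following property. Suppose that $t\ge C$, $\frac{\log t}t\le\varepsilon\le\varepsilon_0$, $|x-wt|\le\varepsilon t$ and $\rho(z)\ge e^{-\varepsilon t}$. If $|z'-z|\le\varepsilon t$, then $\log\frac{\rho(z')}{\rho(z)}$ lies within $C\varepsilon^{1/4}(1+|z'-z|)$ of the interval with endpoints $0$ and $\theta(z'-z)$.*

*Proof.* **Step 1: entropy.** At times up to $2t$ we have $h\le h^*:=Ct$. There, put $\Lambda=\log(h^*/h)\ge0$, with $\rho\Lambda=0$ where $\rho=0$. At a point $z_0$ with $\rho(z_0)>0$, define
$$\phi(\xi)=\frac{h(z_0-\xi)}{h(z_0)},\qquad p=\omega(z_0,\cdot)\,\phi,\qquad I(z_0)=\int\big[(\sqrt p-1)^2+p(1-\omega)\big]d\hat\kappa .$$
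Then $\int p\,d\hat\kappa=1-b/\rho$ and $K(\rho\Lambda)=\rho\int p\,(\Lambda-\log\phi)\,d\hat\kappa$. Also
$$p\log\phi=p\log p-p\log\omega\ge(p-1)+(\sqrt p-1)^2+p(1-\omega).$$
Hence $\rho I+K(\rho\Lambda)\le\rho\Lambda+b$. Where $\rho=0$ all these terms vanish. Iterating, and using $\sum K^jb=\rho$, we get
$$\sum_{j\ge0}K^j(\rho I)\le\rho\,(\Lambda+1).$$

Define
$$F_N(z_0)=\int\big|\rho(z_0-\xi)-e^{-\theta(\xi)}\rho(z_0)\big|\,\pi^{*N}(d\xi).$$
Since $e^{-r\tau}\le\omega$ and $|p-\omega|\le|p-1|+p(1-\omega)$,
$$F_1\le\rho\int|p-\omega|\,d\hat\kappa\le\rho\,(2\sqrt I+I\wedge1)\le3\rho\sqrt I .$$
Cauchy–Schwarz and $K^j\rho\le\rho$ now give $\sum_j(K^jF_1)^2\le9\rho^2(\Lambda+1)$.

By telescoping and $\int e^{-\theta}d\pi\le1$, we have $F_N\le\sum_{i<N}\pi^{*i}*F_1\le\sum_{i<N}K^iF_1$. Therefore, for every $J\ge1$,
$$\min_{j<J}K^jF_N\le3N\rho\sqrt{(\Lambda+1)/J}. \tag{7}$$

**Step 2: concavity.** Let $D_\xi(z_0)$ be the distance from $\rho(z_0-\xi)$ to the interval with endpoints $\rho(z_0)$ and $e^{-\theta(\xi)}\rho(z_0)$. Lemma 5 and (5) give
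$$D_\xi\le KD_\xi+b+b(\cdot-\xi).$$
Also $\int D_\xi\,\pi^{*N}(d\xi)\le F_N$. Iterating and using (7),
$$\int D_\xi\,\pi^{*N}(d\xi)\le3N\rho\sqrt{(\Lambda+1)/J}+2\sum_{j<J+N}\kappa^{*j}*b. \tag{8}$$

To bound the last sum, take $\lambda'=w/(4C_0)$ and $\theta'(t,x)=2C_0|\lambda'|^2t-\lambda'\cdot x$. By Lemma 6(1), $\int e^{-\theta'}d\kappa<\infty$ and $b\le Ce^{\theta'}$. So $\kappa^{*j}*b\le C^{j+1}e^{\theta'}$. Since $\theta'(1,w)<0$, for fixed $N$ the sum is $O(e^{-ct})$ when $J=\lfloor ct\rfloor$ and $|x-wt|\le ct$, with $c$ small.

**Step 3: pointwise comparison.** Let $O$ be the open set of points near which some $\pi^{*N}$ has a density bounded below. It is a nonempty semigroup, stable under adding points of $\operatorname{supp}\pi$. By (6), the open semigroup $\theta(O)$ contains numbers of both signs, so it contains $0$. Fix $N$, $d>0$ and $\xi_0\in\ker\theta$ such that $\pi^{*N}$ has a density bounded below on $B=B(\xi_0,2d)$.

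Suppose first that $|z'-z|\le d$, and put $\bar\rho=\max(\rho(z),\rho(z'))$. At both points, $\Lambda\le C\varepsilon t+\log(\bar\rho/\rho)$ and $\rho\sqrt{\log(\bar\rho/\rho)}\le\bar\rho$. So for small $\varepsilon_0$, (8) gives
$$\int_B\big(D_\xi(z)+D_\xi(z')\big)d\xi\le C\varepsilon^{1/2}\bar\rho .$$
The slab $\{|\xi-\xi_0|\le d,\ |\theta(\xi)|\le\varepsilon^{1/4}\}$ has measure at least $c\varepsilon^{1/4}$. It therefore contains a point $\xi$ with
$$D_\xi(z)+D_{\xi+z'-z}(z')\le C\varepsilon^{1/4}\bar\rho .$$
Thus $\rho(z-\xi)$ is within $C\varepsilon^{1/4}\bar\rho$ both of $\rho(z)$ and of the interval with endpoints $\rho(z')$ and $e^{-\theta(z'-z)}\rho(z')$. This proves the claim when $|z'-z|\le d$.

In general, cut the segment $[z,z']$ into equal steps of length at most $d$. By induction, the hypotheses hold along it with $C\varepsilon$ in place of $\varepsilon$. Adding the estimates completes the proof. ∎

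## 4. Proof of Theorem 1

Let $t_k\to\infty$, $x_k/t_k\to w$ and $\rho(z_k)\to\varrho\in(0,1)$. By Proposition 8, a subsequence of $\rho_k=\rho(z_k+\cdot)$ converges locally uniformly to a function $\Phi\circ\theta$. Here $\Phi>0$, $\Phi(0)=\varrho$, and $\log\Phi$ is nondecreasing and $1$-Lipschitz.

**Step 1: $\Phi$ is a wave profile.** By (5), for every $T$,
$$\Phi(s)\ge\mathbb E\big[1-e^{-r\int_0^T\Phi(s-\theta(Z_\tau))d\tau}\big].$$
So the limits of $\Phi$ lie in $\{0,1\}$, which forces $\Phi(-\infty)=0$ and $\Phi(\infty)=1$.

Take $T=4/r$, and $R$ such that $\theta(Z_\tau)\le R$ on $[0,T]$ with probability at least $3/4$. Then $\Phi(s)\ge2\Phi(s-R)$ for very negative $s$. Hence, for some $c\in(0,1)$,
$$\Phi(s-y)\le Ce^{-cy}\Phi(s)\qquad(s\le0\le y). \tag{9}$$

Let $u_k=u(z_k+\cdot)$ and $U_k^T(z,v)=\mathbb E_v[1-e^{-r\int_0^T\rho_k(z-Z_s)ds}]$. The Markov property gives
$$0\le u_k-U_k^T\le\mathbb E_v\,u_k(z-Z_T,V_T).$$
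Take $\eta=H(\lambda)/(2|\lambda|)$. Since $V_T$ has law $M$, for each fixed $t$,
$$\limsup_k\int_{|x|\le1}\!\int(u_k-U_k^T)\,dM\,dx\le C\,\mathbb P(|Y_T|>\eta T)+\int_{|x|\le1+\eta T}\Phi(\theta(t-T,x))\,dx .$$
The right side tends to $0$ as $T\to\infty$, by Lemma 6(1) and (9). So (3) holds for almost every $s$. It then holds for every $s$, since both sides are monotone and $\Phi$ is continuous.

Moreover $\|u_k-U_k^T\|_{L^1(M)}=\rho_k-\int U_k^T\,dM$. Letting $k\to\infty$ and then $T\to\infty$, Dini's theorem gives the asserted convergence of $u_k$ along the subsequence.

**Step 2: uniqueness.** Let $(\tau_i)$ be an independent Poisson process of rate $r$, and put $T_i=e^{-\theta(Z_{\tau_i})}$. Equation (3) says that $\varphi(e^s)=1-\Phi(s)$ solves
$$\varphi(t)=\mathbb E\prod_i\varphi(tT_i). \tag{10}$$
The weights are non-lattice. By Lemma 6(3), $\mathbb E\sum T_i^\beta=G_w(\beta\lambda)$ equals $1$ at $\beta=1$ and lies in $(1,\infty)$ for $0<\beta<1$.

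Under these conditions, Alsmeyer–Biggins–Meiners [16, Theorem 2.2] prove the following. Suppose (10) is solved by the Laplace transform $\varphi$ of a finite, non-null, nonnegative random variable. Then every nonincreasing $[0,1]$-valued solution that tends to $1$ at $0$ and takes a value in $(0,1)$ has the form $\varphi(c\,\cdot)$.

It remains to show that our $\varphi$ is such a transform. We follow the idea of [17]. Let $\Psi$ be a limit of $\Phi(s_j+\cdot)/\Phi(s_j)$ with $s_j\to-\infty$. By (9) and the Lipschitz bound, we can pass to the limit in $\Phi\circ\theta=K_{\Phi\circ\theta}(\Phi\circ\theta)$, with dominating function $C(e^{-c\theta}+e^{-\theta})\in L^1(\kappa)$. This gives
$$\Psi(s)=\int\Psi(s-\theta(\xi))\,d\kappa .$$
By Deny's theorem [18], a positive solution is a mixture of the exponentials $e^{\beta s}$ with $G_w(\beta\lambda)=1$. So $\Psi=e^s$. In other words, $\Phi(s+y)/\Phi(s)\to e^y$ as $s\to-\infty$.

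Now iterate (10) on a tree, and let $T_\nu$ be the product of the weights leading to the vertex $\nu$. The sums $\sum_{|\nu|=j}T_\nu$ form a mean-one martingale. So $\Upsilon=\limsup_j\max_{|\nu|=j}T_\nu$ has mean at most $1$. It satisfies $\Upsilon=\sup_iT_i\Upsilon_i$ with i.i.d. copies $\Upsilon_i$; Doob's inequality controls the large indices $i$. Since $\mathbb E\sum T_i\Upsilon_i=\mathbb E\Upsilon$, at most one $\Upsilon_i$ is nonzero. Thus $\Upsilon=0$, and
$$\varphi(e^s)=\mathbb E\prod_{|\nu|=j}\big(1-\Phi(s+\log T_\nu)\big)=\lim_{j\to\infty}\mathbb E\exp\Big(-e^s\sum_{|\nu|=j}\Phi(\log T_\nu)\Big).$$
As $\varphi(0+)=1$, $\varphi$ is a Laplace transform of the required kind. The profile is therefore strictly increasing and unique up to translation, and the whole sequence converges. From now on we normalize $\Phi(0)=\frac12$.

**Step 3: uniformity along the ray.** Let
$$g_t(s)=\rho\big(t,(t-s/H(\lambda))w\big),\qquad s\le H(\lambda)t .$$
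At this point $\theta$ equals $s$. For each $\eta>0$, $g_t\to0$ uniformly on $s\le-\eta t$ and $g_t\to1$ uniformly on $s\ge\eta t$. By Proposition 8 the jumps of $g_t$ are uniformly $o(1)$. So there is $m(t)=o(t)$ with $g_t(m(t))\to\frac12$. In particular the wave exists, and $g_t(m(t)+\cdot)\to\Phi$ locally uniformly.

To obtain (4), it suffices to exclude, for large $t$, that $s_1<s_2$ and $g_t(s_1)\ge\varrho_1>\varrho_2\ge g_t(s_2)$ with fixed $\varrho_i\in(0,1)$. Let $s^*=\sup\{s\le s_2:g_t(s)\ge\varrho_1\}$. Then $g_t(s^*)\to\varrho_1$. By local convergence, $g_t>\varrho_2$ on $[s^*,s^*+1]$ and $g_t(s^*+1)>\varrho_1$. This contradicts the definition of $s^*$. ∎

## 5. Proof of Theorem 2

We interpret $h$ as the occupation density of a killed random walk. We then compute the local rate of killing in two ways.

Let $\hat{\mathbb E}$ refer to a path $(Z_s)_{s\le\tau}$ with law $re^{-\theta(Z_\tau)}d\tau\,d\mathbb P$. Its endpoint $\xi=Z_\tau$ has law $\hat\kappa$. Since $H_0$ is finite and convex, regularity implies that $\hat\kappa$ and $\hat b=e^{-\theta}b$ have exponential moments. So does $\Gamma=\sup_{s\le\tau}|Z_s|$. This is clear for bounded velocities and follows from Gaussian concentration for Fokker–Planck.

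Since $\lambda$ minimizes $G_w$, we have $\hat{\mathbb E}\xi=\bar\tau(1,w)$, where $\bar\tau=\hat{\mathbb E}\tau$. Put $\alpha(z)=-\theta(z)=\lambda\cdot(x-wt)$.

Let $\zeta_j$ be a random walk with step law $\hat\kappa$, started from the finite measure $\hat b\,dz$. We write $\mathbf P,\mathbf E$ for this finite measure on paths. Kill the walk at step $j$ with probability $1-\omega(\zeta_j,\zeta_j-\zeta_{j-1})$, and let $\mathsf N$ be the first killing step. From $\rho=\sum K^jb$,
$$\int Fh\,dz=\mathbf E\sum_{j<\mathsf N}F(\zeta_j).$$
The killing location has density
$$q(z)=(\hat\kappa*h+\hat b-h)(z)=\hat{\mathbb E}\Big[\big(1-e^{-r\int_0^\tau\rho(z-Z_s)ds}\big)h(z-Z_\tau)\Big]. \tag{11}$$
The sequence $\alpha_j=\alpha(\zeta_j)$ is a centred random walk.

**Step 1: killing occurs near $\alpha=0$.** We claim that, for $y\ge0$,
$$\mathbf P(\mathsf N\ge j,\ \alpha_j\le-y)+\mathbf P(\mathsf N=j,\ \alpha_j\ge y)\le C(1+j)^{n+1}e^{-cy}. \tag{12}$$
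We may discard the events $|\alpha_j-\alpha_{j-1}|>y/2$ and $|\zeta_{j-1}|>Cj+y$, which have measure at most $Ce^{-cy}$. For the first term, use that the living walk has density at most $h\le e^\alpha$. For the second, $\rho\le C(1+t)e^{-\alpha}$ and the exponential moment of $\Gamma$ show that a step from $z$ is killed with probability at most $C(1+t)e^{-c\alpha(z)}$.

A centred walk with finite variance stays above $-y$ for $j$ steps with probability at most $C(1+y)j^{-1/2}$. With (12), this gives
$$\mathbf P(\mathsf N>j)\le Cj^{-1/2}\log^2j\qquad(j\ge2). \tag{13}$$
By (12) and (13), $\mathbf E|\alpha_{\mathsf N}|\le C+\mathbf E\log^2\mathsf N<\infty$ and $\mathbf E[(\alpha_j)_-;\mathsf N>j]\to0$. Since $\alpha_{j\wedge\mathsf N}$ is a martingale,
$$\mathbf E[(\alpha_j)_+;\mathsf N>j]\to A:=\mathbf E[\alpha_0-\alpha_{\mathsf N}]. \tag{14}$$

We claim that $A>0$. Otherwise $\alpha_{j\wedge\mathsf N}$ converges in $L^1$. By (6) and $\omega>0$, the event $\{\mathsf N>j,\ \alpha_j\ge cj,\ |\zeta_j|\le Cj\}$ has positive measure for large $j$. Let $\sigma=\inf\{i\ge j:\alpha_i\le0\}$. On this event, optional stopping gives
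$$cj\le\mathbf E[\alpha_{\sigma\wedge\mathsf N}\mid\mathcal F_j]\le\mathbf E[\log^2\sigma\mid\mathcal F_j]+\sum_{i>j}\mathbf E[\alpha_i;\ \mathsf N=i,\ \alpha_i>\log^2i\mid\mathcal F_j].$$
The first term is $O(\log^2j)$, because $\mathbf P(\sigma>j+i\mid\mathcal F_j)\le Cj/\sqrt i$. The sum is $O(1)$, because the bound on the second term of (12) also holds conditionally. This is a contradiction for large $j$.

**Step 2: $h$ on an intermediate scale.** Put $\ell=t^{1/20}$. For $F\in C_c(\mathbb R^{1+n})$ define
$$F^t(t',x')=F\Big(\frac{t'-t}{\ell^2},\frac{x'-wt'}\ell\Big).$$
We claim that, for some $C_1>0$,
$$t^{1+n/2}\,\ell^{-n-3}\int F^th\,dz\to C_1A\int F(s,y)\,(\lambda\cdot y)_+\,ds\,dy. \tag{15}$$

We may take $F\ge0$. Let $j_0=\lfloor t^{1/4}\rfloor$. Up to errors smaller than every power of $t$, we have $|\zeta_{j_0}|\le t^{1/3}$, and only $j_0\le j\le t^2$ contribute. With the same errors, on $\{\mathsf N>j_0\}$, (12) gives
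$$\Big\{\min_{j_0\le i\le j}\alpha_i>\log^2t\Big\}\subset\{\mathsf N>j\}\subset\Big\{\min_{j_0\le i\le j}\alpha_i>-\log^2t\Big\}.$$

We use the multidimensional Komlós–Major–Tusnády theorem [19]. A walk with exponential moments can be coupled with a Brownian motion of the same mean and covariance so that their distance over $J$ steps exceeds $C\log J+y$ with probability at most $Ce^{-cy}$. So after step $j_0$ we may replace the walk by this Brownian motion, at the cost of moving the barriers to $\alpha=\beta$ with $\beta=\pm C\log^2t$. Displacements of size $\log^2t$ are negligible on the scale of $F^t$.

Let $\gamma_j$ be the Brownian transition density at time $j$, and let $\varsigma^2=\operatorname{Var}_{\hat\kappa}\alpha$. By reflection, the killed density from $\zeta'$ to $\zeta$ is
$$\gamma_j(\zeta-\zeta')\Big(1-\exp\Big[-\frac{2(\alpha(\zeta)-\beta)_+(\alpha(\zeta')-\beta)_+}{\varsigma^2j}\Big]\Big).$$
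Uniformly for $|\zeta'|+|\zeta-(t,wt)|\le2t^{1/3}$, its sum over $j$ is a Gaussian Riemann sum around $j=t/\bar\tau$. It equals
$$(C_1+o(1))\,t^{-1-n/2}\,(\alpha(\zeta)-\beta)_+(\alpha(\zeta')-\beta)_+ .$$
Integrate in $\zeta$ against $F^t$, and in $\zeta'=\zeta_{j_0}$ over $\{\mathsf N>j_0\}$. By (13) and (14), both signs of $\beta$ give the limit (15).

Now fix $0\le\Psi\in C_c^\infty(\mathbb R^{1+n})$ with $\Psi(0)>0$, and put $I_\Psi=\int\Psi(s,y)\,\delta_0(\lambda\cdot y)\,ds\,dy>0$. By (11),
$$\int\Psi^tq=\int\Psi^t\hat b+\int h(z)\,\hat{\mathbb E}\big[\Psi^t(z+\xi)-\Psi^t(z)\big]dz .$$
The first term is exponentially small. By Taylor's formula, the expectation equals $\ell^{-2}(\mathcal D\Psi)^t+O(\ell^{-3})$, where
$$\mathcal D=\bar\tau\partial_s+\tfrac12\operatorname{Cov}_{\hat\kappa}(y-w\tau):\nabla_y^2 .$$
Points outside a fixed rescaled neighbourhood of $\operatorname{supp}\Psi$ contribute $O(e^{-c\ell})$. So (15) and an integration by parts give
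$$\int\Psi^tq\sim\tfrac12\varsigma^2C_1A\;t^{-1-n/2}\,\ell^{n+1}I_\Psi. \tag{16}$$

**Step 3: the same quantity computed from the wave.** By (15), for each $\eta>0$ and all large $t$ there is a point within $O(\ell^2)$ of $(t,wt)$ at which $|\theta|\le\eta\ell$ and $h\ge t^{-n-2}$. Apply Proposition 8 with $\varepsilon=C\ell^3/t$. It gives $\rho\ge e^{-C\ell^3}$ within distance $O(\ell^3)$ of $(t,wt)$. Since $\ell^3(\ell^3/t)^{1/4}\to0$, a second application gives
$$\rho(z)=(1+o(1))\,g_t(\theta(z))\quad\text{uniformly on }\mathcal Q=\{|z-(t,wt)|\le\ell^3\}, \tag{17}$$
with $g_t$ as in Section 4.

Next we show that, for each $\eta>0$, there is $\varrho_\eta>0$ such that for large $t$
$$|s|\le C\ell^3,\quad g_t(s)\le\varrho_\eta\quad\Longrightarrow\quad g_t(s+1)\ge e^{1-\eta}g_t(s). \tag{18}$$
Take points $z_k$ in this range with $\rho(z_k)\to0$. By Proposition 8, a subsequence of $\rho(z_k+\cdot)/\rho(z_k)$ converges to a positive continuous function $\chi\circ\theta$. By (5) and Fatou's lemma, $\chi\circ\theta\ge\kappa*(\chi\circ\theta)$. So $e^{-s}\chi(s)$ is superharmonic for a centred non-lattice walk. Such a walk is recurrent, so $\chi(s)=e^s$. This proves (18).

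Starting from the point found above, (18) shows that $g_t$ exceeds a fixed positive level at some $s\le C\eta\ell$. Also $m\ge-C\log t$, by Lemma 6(4). Hence $m=m(t)=o(\ell)$.

Write $s=\theta(z)-m$. By (4), (17) and (18), on $\mathcal Q$ we have
$$\rho\le\min\big(1,C_\eta e^{(1-\eta)s}\big),\qquad e^mh=e^{-s}\rho\le C_\eta e^{-\eta s}.$$
Fix a small $\eta\le\frac13$, and use $1-e^{-X}\le\min(1,X^{3\eta})$ in (11). For $z\in\operatorname{supp}\Psi^t$, the integrand of $e^mq(z)$ is then at most $Ce^{C\eta\Gamma}e^{-\eta|s|}$ on paths that stay in $\mathcal Q$. The other paths contribute $O(e^{-c\ell^3})$.

By dominated convergence, $e^mq(z)-q_*(s)\to0$ uniformly for bounded $s$, where
$$q_*(s)=\hat{\mathbb E}\Big[\big(1-e^{-r\int_0^\tau\Phi(s-\theta(Z_{s'}))ds'}\big)\,e^{-s+\theta(Z_\tau)}\,\Phi(s-\theta(Z_\tau))\Big]>0 .$$
Also $e^mq\le Ce^{-\eta|s|}$ on $\operatorname{supp}\Psi^t$. Since $m=o(\ell)$,
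$$\int\Psi^tq\sim e^{-m}\,\ell^{n+1}I_\Psi\int_{\mathbb R}q_* .$$
Comparing with (16), $t^{1+n/2}e^{-m(t)}$ converges to a positive constant. ∎

## 6. Proof of Theorem 3

Write $\mathcal A=\mathcal A'+\delta(\Pi-\mathrm{Id})$, where $\mathcal A'$ has kernel $k-\delta\ge0$. Then
$$\partial_tu+v\cdot\nabla_xu=\mathcal A'u-(\delta+r\rho)u+(\delta+r)\rho .$$
Let $Z'_\tau=(\tau,Y'_\tau)$ be the path associated with $\mathcal A'$, and let $\mathcal E$ be an independent exponential time of rate $\delta$. Duhamel's formula gives $\rho=\mathcal N'\rho+O(e^{-\delta t})$, where
$$\mathcal N'g(z)=(\delta+r)\,\mathbb E\!\int_0^\infty\! g(z-Z'_\tau)\,e^{-\delta\tau-r\int_0^\tau g(z-Z'_s)ds}d\tau=\frac{\delta+r}r\,\mathbb E\big[1-e^{-r\int_0^{\mathcal E}g(z-Z'_s)ds}\big].$$

In this section $\kappa=(\delta+r)e^{-\delta\tau}d\tau\,\mathbb P(Y'_\tau\in dy)$, and $\pi$, $\omega$, $K$ are modified accordingly. Now $\kappa$ is a *finite* absolutely continuous measure. Lemma 5 holds with the same proof, and
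$$|\mathcal N'g-\mathcal N'\tilde g|\le\kappa*|g-\tilde g|. \tag{19}$$

**Proposition 9.** *Every solution $\rho:\mathbb R^{1+n}\to[0,1]$ of $\rho=\mathcal N'\rho$ is independent of $x$ and solves $\rho'=r\rho(1-\rho)$.*

*Proof.* Let $\mathbb H=\{\tau>0\}$. Paths without jumps give
$$\pi\ge ce^{-C\tau}d\tau\,\mathbb P(\tau V_0\in dy). \tag{20}$$
The convex hull of $\operatorname{supp}M$ is $\mathbb R^n$, so every point of $\mathbb H$ is a finite sum of points of $\operatorname{supp}\pi$. Also $\pi^{*2}$ has a density bounded below on balls arbitrarily close to $0$. Hence near each point of $\mathbb H$, some $\pi^{*N}$ has a density bounded below.

By (19), $\rho$ is continuous. Since $\rho\ge\pi^{*N}*\rho$, a zero of $\rho$ forces $\rho=0$ at all earlier times, and then everywhere by Gronwall's lemma. So assume $\rho>0$.

Let $z_j$ be the Markov chain with transition operator $\phi\mapsto K(\rho\phi)/\rho$, started at an arbitrary point $z_0$. Put
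$$g_j(\xi)=\frac{\rho(z_j-\xi)}{\rho(z_j)}.$$
By Lemma 5, both $(g_j(\xi)-1)_\pm$ are submartingales. Since $\int g_j\,d\pi^{*N}\le1$, the $g_j$ satisfy deterministic bounds in $L^1_{\rm loc}(\mathbb H)$. By monotone convergence, $\sup_j\mathbb E g_j(\xi)<\infty$ for almost every $\xi$. So almost surely $g_j\to\chi$ a.e. on $\mathbb H$, where $\chi\in L^1_{\rm loc}(\mathbb H)$ and $\int\chi\,d\pi\le1$.

*The limit is not zero.* Put
$$a_j=\mathbb E\Big[\big(\rho(z_j)/\rho(z_{j+1})\big)^{1/2}\,\Big|\,z_j\Big]=\int g_j^{1/2}\,\omega(z_j,\cdot)\,d\kappa .$$
The integrands are bounded in $L^2(\kappa)$, and $\kappa$ is finite. So $a_j\to0$ on the event that $\chi=0$ a.e. On this event the positive martingale $\rho(z_j)^{-1/2}\prod_{i<j}a_i^{-1}$ tends to infinity, because $\rho\le1$. The event therefore has probability zero.

*The limit is an exponential.* Given $z_j$, the law of $\eta=z_j-z_{j+N}$ dominates $g_j(\eta)\pi^{*N}(d\eta)$. Moreover $g_{j+N}(\xi)=g_j(\xi+\eta)/g_j(\eta)$. So for almost every $\xi$,
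$$\mathbb E\int\min\big(g_j(\eta),\,|g_j(\xi+\eta)-g_j(\xi)g_j(\eta)|\big)\,\pi^{*N}(d\eta)\le\mathbb E\min\big(1,|g_{j+N}(\xi)-g_j(\xi)|\big)\to0 .$$
By Fatou's lemma, almost surely $\chi(\xi+\eta)=\chi(\xi)\chi(\eta)$ for almost all $(\xi,\eta)$ with $\chi(\eta)>0$.

Integrate this identity in $\eta$ over a compact subset of $\{\chi>0\}$ of positive measure. This shows that $\chi$ has a version continuous on $\overline{\mathbb H}$, with $\chi(0)=1$. The identity then holds for all $\xi$ and all small $\eta$ in $\overline{\mathbb H}$. Hence $\chi(\tau,y)=e^{-\mu\tau+\lambda\cdot y}$ for some random $\mu$ and $\lambda$. By (20), $\int\chi\,d\pi\le1$ forces $\lambda=0$.

*Conclusion.* The process $\min(1,g_j(\xi))$ is a bounded supermartingale. So for almost every $\xi=(\tau,y)$,
$$\rho(z_0-\xi)\ge\rho(z_0)\,\mathbb E\min(1,e^{-\mu\tau}).$$
Letting $\tau\downarrow0$ gives $\rho(t_0,x_0-y)\ge\rho(t_0,x_0)$ for all $y$. Since $z_0$ is arbitrary, $\rho$ does not depend on $x$. Differentiating $\rho=\mathcal N'\rho$ gives the logistic equation. ∎

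Now let $t_k\to\infty$. The translates $u_k$ and $(\partial_t+v\cdot\nabla_x)u_k$ are bounded. By velocity averaging [20], averages of $u_k$ against bounded compactly supported functions of $v$ are precompact in $L^1_{\rm loc}$. Approximating $M$ in $L^1$ shows that the $\rho_k$ are precompact too.

By (19) and $\kappa\in L^1$, a subsequence of $\rho_k$ converges locally uniformly to a solution of $\rho=\mathcal N'\rho$. Proposition 9 identifies this limit. If $0<\varrho<1$, it satisfies $1-\rho(t)=\exp(-r\int_{-\infty}^t\rho)$, and this identity also holds for $\varrho=0,1$. The convergence of $u_k$ then follows as at the end of Step 1 of Section 4.

For compactly supported data, $\rho(t,x)\to0$ as $|x|\to\infty$, uniformly for bounded $t$. By Lemma 7, $\rho(t,x)\to1$ as $t\to\infty$ for fixed $x$. The argument of Step 3 of Section 4, applied to $t\mapsto\rho(t,x)$, gives $T(x)$. ∎

## 7. Proof of Theorem 4

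The equation can be written $\partial_tu+v\cdot\nabla_xu=a(\rho-u)+r(1-\rho)u$. Hence
$$h(t,x):=e^{-rt}\rho(t,x)=\mathbb E\Big[\rho_0(x-X_t)\,e^{-r\int_0^t\rho(t-s,\,x-X_s)ds}\Big], \tag{21}$$
where $X$ starts at $0$ and draws a new standard Gaussian velocity at rate $a$. Using $h\le e^{-rt}$ on $|x|\le e^{rt/(2n)}$ and Chebyshev's inequality elsewhere, we get $\int h(t,x)\,dx\le Ce^{-ct}$. In particular $\mathfrak C<\infty$.

Let $R=|x|$ and $\beta_0=\frac32a^{2/3}$. Put
$$\psi(R)=\min_{\tau>0}\Big(a\tau+\frac{R^2}{2\tau^2}\Big)=\beta_0R^{2/3}.$$
The minimum is attained at $\tau_*=(R^2/a)^{1/3}$. The duration and displacement of one flight have joint density $p(\tau,y)=ae^{-a\tau}\tau^{-n}M(y/\tau)$. By Laplace's method,
$$\mathcal J(R):=\int_0^\infty p(\tau,x)\,d\tau\sim\frac{a^{(n+1)/3}}{\sqrt3\,(2\pi)^{(n-1)/2}}\,R^{-(2n-1)/3}e^{-\psi(R)},\qquad \sup_\tau p(\tau,x)\le C\mathcal J(R).$$
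Define $T_*$ by $e^{-rT_*}=\mathfrak C\,e^{(3+r)/(2r)}\mathcal J(R)$. By Theorem 3, the claim $T-T_*\to0$ follows once we prove
$$\lim_{s_0\to-\infty}\ \limsup_{R\to\infty}\ \big|e^{-rs_0}\rho(T_*+s_0,x)-1\big|=0. \tag{22}$$
Steps 1 and 2 below hold uniformly for $t\le C_2R^{2/3}$, for any fixed $C_2$.

**Step 1: there is exactly one long flight.** Let $\Delta_i$ be the displacements of the flights in $[0,t]$. Put $\beta=3\sqrt n\,\beta_0$, and fix $\varepsilon$ with $\beta\varepsilon^{1/3}\le\beta_0/2$. Call a flight *long* if $|\Delta_i|>\varepsilon R$. Let $S$ be the sum of the other displacements. We claim that, for $\frac12<\gamma<1$ and $|e|=1$,
$$\mathbb E\exp\Big(\beta R^{-1/3}|e\cdot S|+\gamma\sum_{\rm long}\psi(|\Delta_i|)\Big)\le C. \tag{23}$$

It suffices to prove this without the absolute value. Let $F(\Delta)=\gamma\psi(|\Delta|)$ for long flights, and $F(\Delta)=\beta R^{-1/3}e\cdot\Delta$ otherwise. In the second case $|F|\le\psi(|\Delta|)/2$. Use symmetry, the bound $e^F\le1+F+F^2e^{|F|}$, and $\psi(\tau|v|)\le a\tau+|v|^2/2$. For $\gamma<\gamma'<1$ they give
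$$\int e^{F(\tau v)}dM(v)\le1+\nu e^{\gamma'a\tau},\qquad\nu=CR^{-2/3}.$$
The right side increases with $\tau$, so we may complete the last flight. If $\tau_i$ are the flight durations and $C'$ is large, the products of $(1+\nu e^{\gamma'a\tau_i})e^{-C'\nu(\tau_i\wedge1)}$ form a supermartingale. Stopping at the flight that contains $t$ gives $\mathbb E\,e^{\sum F(\Delta_i)}\le e^{C'\nu(t+1)}\le C$. This proves (23).

Take $e=x/R$, and write $|\Delta_i|=d_iR$ for the long flights. When $\rho_0(x-X_t)\ne0$, the exponent in (23) is at least
$$\gamma\,\psi(R)\Big[\sum d_i^{2/3}+2\Big(1-\sum d_i\Big)_+\Big]-o(1).$$
Unless there is exactly one long flight, the bracket is at least $1+c(\varepsilon)$, by concavity. Choosing $\gamma$ close to $1$, these paths contribute $o(\mathcal J(R))$ to (21).

**Step 2: domination.** Let $h_R$ be (21) restricted to paths with no long flight, and put
$$\mathfrak h_R(ds,dy)=a^{-1}\delta_0(ds)\,\rho_0(y)\,dy+h_R(s,y)\,ds\,dy .$$
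As $R\to\infty$, $\mathfrak h_R$ increases to a measure $\mathfrak h$ of mass $\mathfrak C/a$.

Decompose a path at its long flight, which occupies $[\sigma,\sigma+\tau]$ with $\tau=t-\sigma-s$. The paths with exactly one long flight contribute
$$\int\mathfrak h_R(ds,dy)\int(\delta_0+a\,d\sigma)\ \mathbb E\Big[W_\sigma\,W'\,p(\tau,x-X_\sigma-y)\,\mathbf 1_{|x-X_\sigma-y|>\varepsilon R};\ \text{no long flight in }[0,\sigma]\Big]. \tag{24}$$
Here $W_\sigma,W'\le1$ are the factors $e^{-r\int\rho}$ accumulated on $[0,\sigma]$ and along the long flight. The atoms at $\sigma=0$ and $s=0$ account for the long flight being the first or the last.

By (23), the event that there is no long flight in $[0,\sigma]$ and $j\le R^{-1/3}|X_\sigma|<j+1$ has probability at most $Ce^{-3\beta_0j}$. The function $p$ is radially decreasing, and
$$\mathcal J(R')\le C\mathcal J(R)\,e^{\beta_0R^{-1/3}(R-R')}\qquad(\varepsilon R\le R'\le R).$$
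So for fixed $(s,y)$ this event contributes at most
$$C\mathcal J(R)\exp\big(-2\beta_0j+\beta_0R^{-1/3}|y|\big).$$

Again by (23), $\int e^{3\beta_0R^{-1/3}|y|}h_R(s,y)\,dy\le C$. Hölder's inequality and $\int h(s,\cdot)\le Ce^{-cs}$ then give $\int_{s\le t}e^{2\beta_0R^{-1/3}|y|}d\mathfrak h_R\le C$. Summing over $j$, we obtain, for large $|x|$,
$$\rho(t,x)\le Ce^{rt}\mathcal J(|x|)\qquad(t\le C_2|x|^{2/3}). \tag{25}$$
By Cauchy–Schwarz, the same bounds allow us to restrict (24) to
$$|X_\sigma|\le NR^{1/3},\qquad s+|y|\le N .$$
The error is at most $\eta_N\mathcal J(R)$, where $\eta_N\to0$ as $N\to\infty$.

**Step 3: the main term.** Let $t=T_*+s_0$, so that $t/\tau_*\to3a/(2r)>1$. By Laplace's method, we may further restrict to $|\tau/\tau_*-1|\le R^{-1/4}$. This removes the atom $\sigma=0$ and gives
$$\frac\sigma{\tau_*}\to\frac{3a}{2r}-1=\frac{3+r}{2r},\qquad p(\tau,x-X_\sigma-y)=p(\tau,x)\exp\Big(\frac{x\cdot X_\sigma}{\tau_*^2}+o(1)\Big).$$
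By the central limit theorem, $X_\sigma/\sqrt\sigma$ is asymptotically Gaussian with covariance $(2/a)\,\mathrm{Id}$. Since $R^2=a\tau_*^3$, the variable $x\cdot X_\sigma/\tau_*^2$ is asymptotically centred Gaussian with variance $(3+r)/r$.

So, with $W_\sigma W'$ replaced by $1$, the expression (24) divided by $\mathcal J(R)$ tends to $\mathfrak Ce^{(3+r)/(2r)}$ as $R\to\infty$ and then $N\to\infty$.

**Step 4: the nonlinear weights.** The long flight passes through the points
$$(t',x')=\big(s+\upsilon\tau,\ y+\upsilon(x-X_\sigma-y)\big),\qquad0\le\upsilon\le1 .$$
Here $rt'\le rN+(1+o(1))\,r\upsilon\tau_*$, while $\psi(|x'|+N)\ge(1-o(1))\frac32a\upsilon\tau_*$. Since $r<a$, we get $rt'\le C_N+\frac23\psi(|x'|)$. So (25) gives $\rho(t',x')\le C_Ne^{-\psi(|x'|)/3}$. The speed of the flight tends to infinity, and therefore $W'\to1$ uniformly.

On the event $\sup_{s'\le t}|X_{s'}|\le N'R^{1/3}$, (25) gives
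$$\rho(t-s',x-X_{s'})\le C_{N'}e^{r(s_0-s')},\qquad\text{so}\qquad W_\sigma\ge1-C_{N'}e^{rs_0}.$$
By Donsker's theorem, the probability of this event tends to $1$ as $N'\to\infty$, uniformly for large $R$. Letting $R\to\infty$, then $s_0\to-\infty$, then $N'\to\infty$, and finally $N\to\infty$ proves (22). ∎

## References

1. E. Bouin, *A Hamilton–Jacobi approach for front propagation in kinetic equations*, arXiv:1406.1898.
2. E. Bouin, V. Calvez, G. Nadin, *Propagation in a kinetic reaction-transport equation: travelling waves and accelerating fronts*, arXiv:1307.8325.
3. E. Bouin, N. Caillerie, *Spreading in kinetic reaction-transport equations in higher velocity dimensions*, arXiv:1705.02191.
4. E. Bouin, V. Calvez, E. Grenier, G. Nadin, *Large scale asymptotics of velocity-jump processes and non-local Hamilton–Jacobi equations*, arXiv:1607.03676.
5. C. Cuesta, S. Hittmeir, C. Schmeiser, *Traveling waves of a kinetic transport model for the KPP-Fisher equation*, SIAM J. Math. Anal. 44 (2012).
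6. M. Bramson, *Convergence of solutions of the Kolmogorov equation to travelling waves*, Mem. Amer. Math. Soc. 44 (1983).
7. J. Gärtner, *Location of wave fronts for the multi-dimensional K-P-P equation and Brownian first exit densities*, Math. Nachr. 105 (1982).
8. J.-M. Roquejoffre, L. Rossi, V. Roussier-Michon, *Sharp large time behaviour in N-dimensional Fisher-KPP equations*, Discrete Contin. Dyn. Syst. 39 (2019).
9. *Bramson correction and convergence to the critical wave for Fisher-KPP equations on $\mathbb Z^d$*, arXiv:2609.10143.
10. E. Bouin, C. Henderson, L. Ryzhik, *The Bramson logarithmic delay in the cane toads equations*, arXiv:1610.03285.
11. G. Faye, J.-M. Roquejoffre, M. Zhang, *Sharp asymptotics for a transport model with a nonlocal condition of the Fisher-KPP type at the boundary*, arXiv:2609.03869.
12. E. Bouin, J. Garnier, C. Henderson, F. Patout, *Thin front limit of an integro-differential Fisher–KPP equation with fat-tailed kernels*, arXiv:1705.10997.
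13. P. Dyszewski, N. Gantert, T. Höfelsauer, *The maximum of a branching random walk with stretched exponential tails*, Ann. Inst. H. Poincaré Probab. Statist. 59 (2023).
14. V. Kaimanovich, A. Vershik, *Random walks on discrete groups: boundary and entropy*, Ann. Probab. 11 (1983).
15. F. Hamel, J. Nolen, J.-M. Roquejoffre, L. Ryzhik, *A short proof of the logarithmic Bramson correction in Fisher-KPP equations*, Netw. Heterog. Media 8 (2013).
16. G. Alsmeyer, J. D. Biggins, M. Meiners, *The functional equation of the smoothing transform*, Ann. Probab. 40 (2012), 2069–2105.
17. J. D. Biggins, A. E. Kyprianou, *Seneta–Heyde norming in the branching random walk*, Ann. Probab. 25 (1997).
18. J. Deny, *Sur l'équation de convolution $\mu=\mu*\sigma$*, Séminaire Brelot–Choquet–Deny 4 (1959–60).
19. A. Yu. Zaitsev, *Multidimensional version of the results of Komlós, Major and Tusnády for vectors with finite exponential moments*, ESAIM Probab. Stat. 2 (1998).
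20. F. Golse, P.-L. Lions, B. Perthame, R. Sentis, *Regularity of the moments of the solution of a transport equation*, J. Funct. Anal. 76 (1988).
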